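\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}[theorem]{Question}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\PP{\mathbb P}
\def\DD{\mathbb D}
\def\mc{\mathcal}
\def\rot{\mathrm{rot}}
\def\pf{\noindent{\bf Proof. }}
\def\done{ q.e.d.\medskip}

\title[Orbi-conifolds and vanishing cycles]{Orbi-conifold transitions and Donaldson's question on vanishing cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we study Lagrangian spheres on smoothings and resolutions of varieties with the singularities
$$
\{y_0^e+\cdots+y_n^e=0\}/\mu_k .
$$
For every $n\geq 2$ we construct a projective $n$-fold that contains Lagrangian spheres but is not even homotopy equivalent to a smooth fibre of a K\"ahler nodal degeneration. We also construct simply connected $n$-folds that contain Lagrangian spheres and have no nodal degeneration. Hence Donaldson's question on vanishing cycles has a negative answer in every dimension $n\geq 2$, even if one is free to change the complex structure.
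\end{abstract}
\maketitle

\section{Introduction}

In \cite{Do}, Donaldson asked whether every Lagrangian sphere in a projective manifold comes from a degeneration. The model is the node
$$
\{y_0^2+\cdots+y_n^2=0\},
$$
whose smoothing contains a Lagrangian $n$-sphere, the vanishing cycle. The question is basic to the comparison of symplectic and algebraic conifold transitions (\cite{STY}, \cite{ST}), since the former start from Lagrangian spheres and the latter from vanishing cycles. In this paper we answer it in all dimensions, and in a form that does not depend on the complex structure.

\subsection{Lagrangian spheres and vanishing cycles}
A {\em nodal degeneration} is a flat proper holomorphic map $\mc X\to\Delta$ to a disc, with connected fibres, such that the central fibre is the only singular fibre and all its singularities are nodes. It is {\em K\"ahler} if $\mc X$ is a K\"ahler manifold. There are two ways to read the question.

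\begin{question}\label{quest}
Let $L$ be a Lagrangian sphere for a K\"ahler form on a projective $n$-fold $U$.
\begin{enumerate}
\item Is $L$ a vanishing cycle of a nodal degeneration of $U$?
\item Is the pair $(U,L)$ at least symplectomorphic to a smooth fibre of some K\"ahler nodal degeneration, together with a vanishing cycle?
\end{enumerate}
\end{question}

For curves the answer is positive. For $n=3$, Greer \cite{Gr} found homologically essential Lagrangian spheres in rigid Calabi--Yau threefolds. By \cite[Lemma 4.4]{ST} these answer both parts negatively. The argument uses $c_1=0$, $b_3=2$ and the infinite order of a transvection, and Greer records the case of surfaces as unknown.

Recently Akhmedov--Katzarkov \cite{AK} and Akhmedov--Auroux--Katzarkov \cite{AAK} found Lagrangian spheres on Horikawa surfaces whose classes lie outside the span of the algebraic vanishing cycles. This concerns part (1) for $n=2$. Their surfaces do have nodal degenerations, and in \cite{AAK} the extra classes come from the vanishing cycles of a second complex structure on the same symplectic manifold. To our knowledge, part (2) was open for $n=2$, and neither part had been settled for $n\geq4$.

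On a manifold with ample canonical bundle, ``Lagrangian'' will refer to the K\"ahler--Einstein form. By Moser's theorem, any K\"ahler form in the same class would do equally well. Our first theorem is

\begin{theorem}\label{thm1}
For every $n\geq2$ there is a projective $n$-fold $M$ with ample canonical bundle such that
\begin{enumerate}
\item $M$ contains Lagrangian spheres in infinitely many homology classes;
\item no smooth fibre of a K\"ahler nodal degeneration is homotopy equivalent to $M$.
\end{enumerate}
Hence both parts of Question \ref{quest} have a negative answer for every $n\geq 2$.
\end{theorem}

\subsection{Simply connected examples}
The obstruction in Theorem \ref{thm1} uses the fundamental group. Our second theorem shows that nodal degenerations can also be entirely absent when the group is trivial.

\begin{theorem}\label{thm2}
For every $n\geq2$ there are simply connected projective $n$-folds $V$, with $K_V$ ample and $K_V^n$ arbitrarily large, such that
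\begin{enumerate}
\item $V$ contains Lagrangian spheres in infinitely many homology classes;
\item no complex manifold deformation equivalent to $V$ is a fibre of a nodal degeneration, K\"ahler or not.
\end{enumerate}
\end{theorem}

We do not know whether Question \ref{quest}(2) fails for some simply connected surface.

\subsection{Orbi-conifolds}
A similar construction appears in the work of Chen--Li--Zhang--Zhao \cite{CLZZ}. They replace the conifold by a cyclic quotient of a branched cover of it, which they call an orbi-conifold. They then study its smoothing and its resolutions equivariantly, by comparison with the base of the branched cover. We use their term for scalar quotients of Fermat cones. The manifold $M$ is a smoothing of a variety with such singularities, and $V$ is a resolution of one. In both cases the spheres lie over real simplices in the base. On $M$ the quotient makes the branching visible in $\pi_1$. On $V$ the quotient kills $\pi_1$, and the resolved points make the branch divisor rigid.

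Several ideas are borrowed. The fibres of sum maps on products of curves, and their topology, come from Dimca--Papadima--Suciu \cite{DPS}. Recovering a variety from its irrational pencils is a method of Catanese \cite{Ca}. Covers branched along arrangements go back to Hirzebruch \cite{Hi}. Their deformations were studied character by character by Pardini \cite{Pa}, and Bauer--Catanese \cite{BC} proved rigidity results in this way.

\section{Local models}\label{sec_local}

Throughout, $n\geq2$, and $e$ is an even integer with $e/2$ odd. Put $\zeta=\exp(2\pi i/e)$ and
$$
W_c=\{y\in\C^{n+1}\mid y_0^e+\cdots+y_n^e=c\},\qquad W=W_0 .
$$

\subsection{Local orbi-conifolds and their resolutions}\label{sec_res}
Let $\mu_k$ act on $W$ by scalars. We call $W/\mu_k$ a {\em local orbi-conifold}. Let $\Phi\subset\PP^n$ be the Fermat hypersurface of degree $e$. The blow-up $\tilde W$ of the origin is the total space of $\mc O_\Phi(-1)$. Hence $\tilde W/\mu_k$ is the total space of $\mc O_\Phi(-k)$, and it resolves $W/\mu_k$. The map $\tilde W\to\tilde W/\mu_k$ is ramified exactly along $\Phi$, with index $k$.

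We use two standard facts. The hypersurface $\Phi$ is simply connected if $n\geq3$ or $n=e=2$. If $n\geq3$, then $H^1(\Phi,\mc O(-k))=0$ for all $k$.

\subsection{The deformation of $W$}
For $c>0$ set $S=W_c\cap\R^{n+1}$.

\begin{lemma}\label{lem_sphere}
$S$ is diffeomorphic to $S^n$, and each reflection $y_k\mapsto-y_k$ reverses its orientation. If $m$ is even and $\zeta^mS$ meets $S$, then $\zeta^m=1$.
\end{lemma}
\pf Since $e$ is even, radial projection identifies $S$ with the unit sphere. If $\zeta^mS$ meets $S$, then $\zeta^m$ is real. Its order divides the odd number $e/2$, so it equals $1$.\done

\section{The global orbi-conifolds}\label{sec_global}

\subsection{The curves}\label{sec_curves}
We use two sets of data. Each gives a curve $B$ with an additive coordinate $z$ and an action of $\mu_r$ by multiplication. Each also gives a finite group $I\subset B$, a subset $R\subset I$ and a vector $a=(a_0,\dots,a_n)\in\Z^{n+1}$.

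\smallskip\noindent{\em Elliptic data} ($n\geq2$). Put
$$
e=4n+2,\quad r=4,\quad B=\C/q\Z[i],\quad I=\Z[i]/q\Z[i],
$$
and $a=(-3n-1,3,\dots,3)$. Let $R$ be the union of the $\mu_4$-orbits of the $e$ integers
$$
2,\ 4,\ 3n,\ 3n+2,\qquad 4n+2,\ 4n+4,\ \dots,\ 12n-4 .
$$
Here $q$ is a sufficiently large multiple of $4e$.

\smallskip\noindent{\em Toric data} ($n=2$). Let $q\geq28$ be a multiple of $4$. Let $B=\PP^1$ be the compactification of $\C/q\Z$ given by $x=\exp(2\pi iz/q)$. Put
$$
e=2,\quad r=1,\quad I=\Z/q\Z,\quad R=\{0,\pm2,\pm3,q/2\},\quad a=(1,-1,-1).
$$

In both cases set $\Lambda=I\setminus R$ and $N=|\Lambda|$. Let $h:I\to\Z/2$ be the parity, $h(u+iv)=u+v$. The following properties are immediate.
\begin{itemize}
\item[(D1)] $|I|>4|R|$, and $\Lambda$ is invariant under $\mu_r$ and under $z\mapsto\bar z$. If $r=4$, then $\Lambda$ contains the group $B[2]$ of $2$-torsion points, and $h$ vanishes on $B[2]$.
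\item[(D2)] $re$ divides $N$. Both parities occur in $\Lambda$, and the number of $\mu_r$-orbits in $\Lambda$ with $h=1$ is even.
\item[(D3)] $\sum a_j=-1$. All $a_j$, as well as $a_1+2$ and $a_2+2$, lie in $\Lambda$. No $a_j\pm1$ lies in $\Lambda$.
\end{itemize}
Set
$$
Q=\Z/re\oplus\Z/2,\qquad Q_0=r\Z/re\oplus\Z/2,\qquad \iota_\lambda=(r,h(\lambda))\in Q_0 .
$$
The elements $\iota_\lambda$, $\lambda\in\Lambda$, have order $e$ and generate $Q_0$.

\begin{lemma}\label{lem_curve}
There is a connected curve $C$ of genus at least $2$ with an action of $Q$, and a quotient map $\varphi:C\to C/Q_0=B$, such that:
\begin{enumerate}
\item $(l,\epsilon)\in Q$ acts on $B$ as multiplication by $\exp(2\pi il/r)$;
\item $\varphi$ is branched exactly over $\Lambda$, with inertia group $\langle\iota_\lambda\rangle$ over $\lambda$;
\item if $(l,\epsilon)\neq0$ fixes $w\in C$, then $l\neq0$ and $\lambda=\varphi(w)\in\Lambda$. In a coordinate $y$ at $w$ with $y^e=z-\lambda$, it acts by $y\mapsto\exp(2\pi il/re)\,y$.
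\end{enumerate}
\end{lemma}
\pf Let $s(\lambda)$ be the size of the $\mu_r$-orbit of $\lambda\in\Lambda$, and put $g_\lambda=(s(\lambda),h(\lambda))\in Q$. This element depends only on the orbit. It has order $re/s(\lambda)$, so $\langle g_\lambda\rangle$ injects into $\Z/re$. The $g_\lambda$ generate $Q$, and by (D2) their sum over all orbits is zero.

By Riemann's existence theorem there is a connected $Q$-cover $C\to B/\mu_r\cong\PP^1$, branched exactly over $\Lambda/\mu_r$, with the following property. At a point over the orbit of $\lambda$, the element $g_\lambda$ generates the stabilizer and rotates the tangent line by $2\pi s(\lambda)/re$.

The cyclic covers $C/Q_0$ and $B$ of $B/\mu_r$ have the same local monodromies, so they are equivariantly isomorphic. This gives (1). By (D1), $\langle g_\lambda\rangle\cap Q_0=\langle\iota_\lambda\rangle$, which gives (2). An element fixing $w$ multiplies $z-\lambda$, hence also $y$, by a constant. This gives (3). The genus bound follows from Riemann--Hurwitz.\done

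\subsection{The smoothing and the resolution}\label{sec_MV}
For the elliptic data and $c\in\{0,\frac12\}$, let
$$
A_c=\{z_0+\cdots+z_n=c\}\subset B^{n+1}.
$$
For the toric data we use only $c=0$. Then $A_0\subset(\PP^1)^3$ is the closure of $\{x_0x_1x_2=1\}$, the smooth del Pezzo surface of degree $6$. Let $X_c\subset C^{n+1}$ be the preimage of $A_c$. We write
$$
A=A_0,\qquad X=X_0,\qquad Z=A\cap\Lambda^{n+1}.
$$

The hypersurfaces $H_{j,\lambda}=\{z_j=\lambda\}\subset A_c$, $\lambda\in\Lambda$, are smooth. They have normal crossings, except at the points of $Z$ when $c=0$. Locally $X_c$ is obtained by taking $e$-th roots of their equations. Therefore $X_{1/2}$ is smooth, and $X$ is smooth except over $Z$, where it has the singularity $W$. The group $Q_0^{n+1}$ of the cover $X_c\to A_c$ is abelian and is generated by inertia groups. Hence $X_c$ is connected.

Define
$$
P=\Big\{\big((l,\epsilon_0),\dots,(l,\epsilon_n)\big)\in Q^{n+1}\ \Big|\ \sum\epsilon_j=0\Big\},\qquad P_0=P\cap Q_0^{n+1}.
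$$
Then $P$ preserves $X$, $P_0$ preserves each $X_c$, and $P/P_0=\mu_r$. By Lemma \ref{lem_curve}(3), a nontrivial element of $P$ can fix only points over $\Lambda^{n+1}$, and at such a point it acts as a scalar. So $P_0$ acts freely on $X_{1/2}$, and the singularities of $X/P$ and $X/P_0$ are local orbi-conifolds. Let $\tilde X$ be the blow-up of the singular points of $X$.

\begin{defn}
For $n\geq2$, using the elliptic data, put
$$
M=X_{1/2}/P_0 .
$$
Using the toric data for $n=2$ and the elliptic data for $n\geq3$, put
$$
V=\tilde X/P,\qquad V'=\tilde X/P_0 .
$$
\end{defn}
By \S\ref{sec_res} these are projective manifolds. For $n=2$ we have $V=V'$.

\subsection{The comparison between $V$ and $A$}\label{sec_compare}
Let $b:Y\to A$ be the blow-up of $Z$, with exceptional divisors $E_p$, and let $E=\sum E_p$. The strict transforms $\tilde H_{j,\lambda}$ form a normal crossing divisor $D$. We have $Y=\tilde X/Q_0^{n+1}$, so there is a Galois cover
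$$
\pi:V'\to Y\quad\text{with group}\quad G=Q_0^{n+1}/P_0 .
$$
Let $\gamma_j\in G$ be the class of $(r,0)$ in the $j$-th factor. Let $\delta$ be the class of $(0,1)$ in any factor. Then $G$ is the abelian group with these generators and the relations
$$
e\gamma_j=0,\qquad \sum\gamma_j=0,\qquad 2\delta=0 .
$$
In particular $|G|=2e^n$.

For $p=(\lambda_j)\in Z$ we have $\sum h(\lambda_j)=0$, so $(\iota_{\lambda_j})_j\in P_0$. Thus over a neighborhood of $p$ the manifold $V'$ consists of copies of $\tilde W/\mu_e$, and $\pi$ is not branched along $E_p$. Locally on $Y$, the map $\pi$ is given by $e$-th roots of the equations of the components of $D$. The inertia group along $\tilde H_{j,\lambda}$ is generated by $\gamma_j+h(\lambda)\delta$, which multiplies the corresponding root by $\zeta$.

Let $f_j$ be the numerical class of a fibre of $z_j:A\to B$. The class $F=\sum f_j$ is ample on $A$. We use the same letters for pull-backs to $Y$.

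\begin{prop}\label{prop_ample}
$K_M$ and $K_V$ are ample, and $K_V^n\to\infty$ as $q\to\infty$.
\end{prop}
\pf The normal bundle of $X_{1/2}$ in $C^{n+1}$ is trivial. Hence its canonical bundle is ample, and so is $K_M$.

The map $V'\to V$ is ramified only over $E$. Its index $r_p$ over $E_p$ is at most $4$, and it is $1$ unless $r=4$ and $p\in B[2]^{n+1}$. So $K_V$ pulls back to $\pi^*\Theta$, where
$$
\Theta=K_Y+\Big(1-\frac1e\Big)D-\sum(r_p-1)E_p .
$$
Since $K_Y=K_A+(n-1)E$ and $D\equiv NF-(n+1)E$, we get
$$
\Theta\equiv\Big(1-\frac{n+1}{2e}\Big)(NF-2E)+\frac{(n-1)N}{2e}F+K_A-\sum(r_p-1)E_p .
$$

Let $\ell\subset Y$ be an irreducible curve that meets $E$ but does not lie in it. At least two of the $z_j$ are nonconstant on $\ell$, because their sum is zero. For each such $j$ and each $\Lambda'\subset\Lambda$, pulling back the divisor $\Lambda'$ by $z_j$ gives
$$
|\Lambda'|\,f_j\cdot\ell\ \geq\sum_{p\in Z\cap(\Lambda')^{n+1}}E_p\cdot\ell .
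$$
Taking $\Lambda'=\Lambda$ shows that $NF-2E$ is nef. For $r=4$, taking $\Lambda'=B[2]$ shows that $6F-\sum(r_p-1)E_p$ is nef.

Thus $\Theta$ is the sum of a nef, $b$-ample class and a multiple $\alpha F$. For the toric data $K_A=-F$ and $\alpha=N/4-1$. For the elliptic data $K_A=0$ and $\alpha=(n-1)N/2e-6$. In both cases $\alpha>0$, so $\Theta$ is ample. Also $\Theta^n\geq\alpha^nF^n\to\infty$.\done

\subsection{Universal covers}\label{sec_univ}
Let $\DD$ be the universal cover of $C$, and let $\hat B$ be that of $B$. Let
$$
\Pi\supset\Pi_0\supset\Pi_1
$$
be the groups of deck transformations of $\DD$ over $B/\mu_r$, $B$ and $\hat B$ respectively. Then $\Pi/\pi_1(C)=Q$ and $\Pi_0/\pi_1(C)=Q_0$. The group $\Pi_0$ is the orbifold fundamental group of $B$ with cone points of order $e$ at $\Lambda$. The group $\Pi_1$ is generated by the torsion elements of $\Pi_0$. Since inertia groups generate $Q_0$, the map $\pi_1(C)\to\pi_1(B)$ is onto.

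Let $\hat A_c\subset\hat B^{n+1}$ be the hyperplane $\sum z_j=c$ for the elliptic data, and $A$ itself for the toric data. Let $\hat X_c\subset\DD^{n+1}$ be its preimage.

\begin{lemma}\label{lem_univ}
$\hat X_c$ is $(n-1)$-connected, and it is the universal cover of $X_c$. In particular $\pi_1(X_c)$ injects into $\pi_1(C)^{n+1}$.
\end{lemma}
\pf For the toric data, $X$ is an ample divisor in $C^3$, and this is the Lefschetz theorem.

For the elliptic data we argue as in \cite{DPS}. The sum map $C^{n+1}\to B$ is onto on $\pi_1$ and has finitely many critical points. Pull it back to $\C$. We get a proper map $\Omega\to\C$ with isolated critical points, where $\Omega$ is a connected covering space of $C^{n+1}$. The fibre over $c$ is $X_c$. Passing over any other critical value attaches $(n+1)$-cells. So $\Omega$ is, up to homotopy, $X_c$ with $(n+1)$-cells attached. The universal cover of $\Omega$ is the contractible space $\DD^{n+1}$, and the preimage of $X_c$ in it is $\hat X_c$.\done

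\section{Lagrangian spheres on $M$ and $V$}\label{sec_spheres}

In this section, either $U=M$ and $c=\frac12$, or $U=V$ and $c=0$.

\subsection{Three spheres}
Let $\mathbf u_0,\dots,\mathbf u_n$ be the standard basis of $\R^{n+1}$. Put $a^0=a$, and $a^k=a+2\mathbf u_k$ for $k=1,2$. In the real hyperplane $\sum z_j=c$ consider the simplices
$$
\Sigma_0=\{z_j\geq a^0_j\text{ for all }j\},\qquad
\Sigma_k=\{z_j\leq a^k_j\text{ for all }j\},\quad k=1,2 .
$$
The intersection $\Sigma_0\cap\Sigma_k$ is the single point $v_k=a+(1+c)\mathbf u_k$, and $\Sigma_1\cap\Sigma_2=\emptyset$. The union of the three simplices embeds in $A_c$. For $r=4$ it is disjoint from its images under $\mu_4\setminus\{1\}$, as one sees from the coordinate $z_0$.

By (D3), the interval $z_j(\Sigma_k)$ meets $\Lambda$ only at $a^k_j$. Choose a thin, conjugation invariant disc around it with the same property. Let $O_j^k\subset C$ be a component of its preimage. It has a coordinate $y_j$ such that
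$$
z_j=a_j+y_j^e\quad(k=0),\qquad z_j=a^k_j-y_j^e\quad(k=1,2).
$$
In the chart $\prod_jO^k_j$, the variety $X_c$ is an open subset of $W_{1+c}$ if $k=0$, and of $W_{1-c}$ if $k=1,2$. This subset contains the real sphere. We thus get a sphere $S_k$ in the smooth locus of $X_c$, lying over $\Sigma_k$.

Exactly two points of $S_0$ lie over $v_k$. The group $Q_0^{n+1}$ is transitive on the fibres of $X_c\to A_c$. So we may and do choose the chart for $S_k$, $k=1,2$, so that $S_k$ contains one of these two points. Let $L_k$ be the image of $S_k$ in $U$.

\begin{lemma}\label{lem_lag}
Each $L_k$ is an embedded Lagrangian sphere.
\end{lemma}
\pf The quotient map is a local isomorphism along $S_k$. Suppose $\kappa\in P$ takes a point of $S_k$ into $S_k$. Its image in $\mu_r$ is trivial by the disjointness above, so $\kappa\in P_0$. Its $j$-th component preserves $O^k_j$, hence equals $m_j\iota_{a^k_j}$ for some $m_j\in\Z/e$. By the definition of $P$, all the $m_j$ equal one $m$, and
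$$
0=m\sum_jh(a^k_j)=m\,h(\pm1)\in\Z/2 .
$$
So $m$ is even, and $\kappa$ acts in the chart as $\zeta^m$. By Lemma \ref{lem_sphere}, $\kappa$ is trivial. Hence $L_k$ is embedded.

Complex conjugation descends to $B/\mu_r$. It reverses the orientation, and $g_{\bar\lambda}=g_\lambda$. So it takes the monodromy homomorphism of $C$ to its negative. It therefore lifts to antiholomorphic automorphisms of $C$, and these conjugate each element of $Q$ to its inverse. After composing with an element of $Q$, we get such a lift $\sigma_j$ that is $y_j\mapsto\bar y_j$ on $O^k_j$.

The map $(\sigma_0,\dots,\sigma_n)$ preserves $X_c$ and normalizes $P$ and $P_0$. It induces an antiholomorphic automorphism $\sigma$ of $U$ that fixes $L_k$ pointwise. The K\"ahler--Einstein form $\omega$ with $\mathrm{Ric}(\omega)=-\omega$ exists and is unique by the Aubin--Yau theorem. Hence $\sigma^*\omega=-\omega$, and $\omega$ vanishes on $L_k$.\done

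\subsection{Their homology classes}

\begin{lemma}\label{lem_int}
$L_0\cdot L_1=\pm2$, $L_0\cdot L_2=\pm2$ and $L_1\cdot L_2=0$.
\end{lemma}
\pf Projecting to the simplices shows that $L_1\cap L_2=\emptyset$, and that $L_0\cap L_k$ lies over $v_k$.

At the chosen common point of $S_0$ and $S_k$, the functions $y_j$, $j\neq k$, of either chart are coordinates on $X_c$. The two choices of $y_j$ differ by an $e$-th root of $-1$, which is not real. So the intersection is transverse there.

Let $\nu\in Q_0^{n+1}$ be the element $(e/2)\iota_{a_k}$ of the $k$-th factor. Since $\iota_{a_k}=\iota_{a_k+2}$, it acts in both charts by $y_k\mapsto-y_k$. It induces a holomorphic automorphism of $U$ that preserves $L_0$ and $L_k$ and reverses both orientations. It exchanges the two points of $L_0$ over $v_k$. Hence both points lie in $L_k$, and they have the same sign.\done

\begin{prop}\label{prop_inf}
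$U$ contains Lagrangian spheres in infinitely many homology classes.
\end{prop}
\pf The Dehn twist $\tau_k$ along $L_k$ is a symplectomorphism, and it acts on $H_n(U;\mathbb Q)$ by the Picard--Lefschetz formula. If $n$ is odd, then
$$
\tau_0^m[L_1]=[L_1]\pm2m[L_0],
$$
and $[L_0]\neq0$ by Lemma \ref{lem_int}.

If $n$ is even, then $L_0^2=L_1^2=\pm2$ and $\tau_k$ is the reflection in $[L_k]$. Orient the spheres so that $L_0\cdot L_1=-L_0^2$. Then $u=[L_0]+[L_1]$ is fixed by $\tau_0$ and $\tau_1$, and
$$
(\tau_0\tau_1)^m[L_0]=[L_0]+2mu .
$$
Finally $u\neq0$, because $u\cdot L_2=\pm2$.\done

\section{Proof of Theorem \ref{thm1}}

By Propositions \ref{prop_ample} and \ref{prop_inf}, only part (2) remains. We use the orbifold form of the Siu--Beauville theorem, due to Catanese (see \cite{Ca}, \cite{Py}).

\begin{theorem}\label{thm_SB}
Suppose the fundamental group of a compact K\"ahler manifold maps onto a cocompact Fuchsian group with finitely generated kernel. Then the manifold has a holomorphic map with connected fibres onto a curve, such that the given homomorphism is, up to an isomorphism of the target, the natural map onto the orbifold fundamental group of the curve. The cone orders are the multiplicities of the fibres.
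\end{theorem}

\subsection{The structure of a central fibre}
By Lemma \ref{lem_univ}, $\pi_1(M)$ is a subgroup of $\Pi_0^{n+1}$. Its image in $(\Pi_0/\Pi_1)^{n+1}=H_1(B;\Z)^{n+1}$ is the lattice of vectors with sum zero.

Each projection $\mathrm{pr}_j:\pi_1(M)\to\Pi_0$ is onto and has finitely generated kernel. Indeed, the fibres of the $j$-th projection $X_{1/2}\to C$ are hypersurfaces in $C^n$ with isolated singularities, so they are reduced. The general fibre is connected, as in \S\ref{sec_MV}. Hence
$$
\pi_1(\text{general fibre})\to\pi_1(X_{1/2})\to\pi_1(C)\to1
$$
is exact. The claim follows because the finite group $P_0$ maps onto $Q_0$.

Now suppose that a K\"ahler nodal degeneration has smooth fibres homotopy equivalent to $M$. Let $M_0$ be its central fibre. Collapsing the vanishing cycles gives a map $M\to M_0$ of degree $\pm1$. Up to homotopy, $M_0$ is $M$ with $(n+1)$-cells attached. In particular $\pi_1(M_0)=\pi_1(M)$. The blow-up $\tilde M_0$ of the nodes is a compact K\"ahler manifold with the same fundamental group. Let $X^\dagger\to M_0$ be the finite unramified cover given by $\pi_1(X_{1/2})$.

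\begin{prop}\label{prop_rec}
There are an elliptic curve $B'$, a point $c'\in B'$, and $Q_0$-covers $\varphi_j:C_j\to B'$, each branched over $N$ points with index $e$, such that the following holds. The hypersurface
$$
X'=\Big\{\sum\varphi_j(w_j)=c'\Big\}\subset C_0\times\cdots\times C_n
$$
is irreducible, and its singularities, if any, are of type $W$. There is a bimeromorphic morphism $\psi:X^\dagger\to X'$, and $\pi_1(X^\dagger)\to\prod\pi_1(C_j)$ is injective.
\end{prop}
\pf Apply Theorem \ref{thm_SB} to $\tilde M_0$ and $\mathrm{pr}_j$. A cocompact Fuchsian group determines its genus and its cone orders. So we get a fibration $p_j:\tilde M_0\to B_j$ over an elliptic curve, with exactly $N$ multiple fibres, each of multiplicity $e$. Moreover $H_1(B_j;\Z)=\Pi_0/\Pi_1=H_1(B;\Z)$.

The image of the Albanese torus of $\tilde M_0$ in $\prod B_j$ is a complex subtorus. Its lattice consists of the vectors with sum zero. Hence each $B_j$ maps isomorphically onto the quotient torus $B'$. With these identifications, $\sum p_j$ is a constant $c'$.

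Let $C_j\to B'$ be the orbifold cover defined by $\Pi_0\to Q_0$. The statements about $X'$ follow as in \S\ref{sec_MV}. Since $\mathrm{pr}_j$ maps $\pi_1(X_{1/2})$ into $\pi_1(C)$, the map $p_j$ lifts to a holomorphic map from the blow-up of $X^\dagger$ to $C_j$. This lift contracts the exceptional quadrics. So we get $\psi:X^\dagger\to X'$, and the injectivity follows from Lemma \ref{lem_univ}.

The projections $X'\to C_1\times\cdots\times C_n$ and $X_{1/2}\to C^n$ both have degree $|Q_0|$. The targets are aspherical. Therefore the composite
$$
X_{1/2}\to X^\dagger\to C_1\times\cdots\times C_n
$$
is homotopic to the second projection followed by a homotopy equivalence. It follows that $\psi$ has degree one.\done

\subsection{The case $n\geq3$}
The variety $X^\dagger$ has a node. The variety $X'$ has none, since $e>2$. So $\psi$ is not an isomorphism. As $X'$ is normal, some fibre of $\psi$ has an irreducible component $\Psi$ of positive dimension.

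This component maps to a point of $\prod C_j$. By the injectivity in Proposition \ref{prop_rec}, it lifts to the universal cover of $X^\dagger$. Up to homotopy, that cover is $\hat X_{1/2}$ with cells of dimension $n+1\geq4$ attached. It is $2$-connected by Lemma \ref{lem_univ}. So the K\"ahler class of the degeneration pulls back to zero on $\Psi$. This is impossible, because $\Psi$ is compact and has positive volume.

\subsection{The case $n=2$}
By Atiyah's simultaneous resolution \cite{At}, $\tilde M_0$ is diffeomorphic to a smooth fibre of the degeneration. So the minimal resolution $\tilde X^\dagger$ of $X^\dagger$ is homotopy equivalent to $X_{1/2}$.

Let $g$ be the common genus of $C$ and the $C_j$. A smooth fibre of the sum map $\prod C_j\to B'$ has total Chern class $\prod(1-K_{C_j})$. Hence it has
$$
c_2=3|Q_0|(2g-2)^2,\qquad c_1^2=2c_2,
$$
and signature zero. The same holds for $X_{1/2}$. Thus $\tilde X^\dagger$ has the same Euler number and signature as that smooth fibre. By Noether's formula and flatness,
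$$
\chi(\mc O_{\tilde X^\dagger})=\chi(\mc O_{X'}).
$$
Since $\tilde X^\dagger$ resolves $X'$, all the singularities of $X'$ are rational. But $W$ is a cone over a curve of positive genus, so it is not rational. Hence $X'$ is smooth.

Now $\tilde X^\dagger\to X'$ is a bimeromorphic morphism of smooth surfaces with the same Euler number, so it is an isomorphism. But $\tilde X^\dagger$ contains a rational curve and $\prod C_j$ does not. This contradiction completes the proof of Theorem \ref{thm1}.\done

\section{The fundamental group and the deformations of $V$}

\subsection{An additive lemma}
Both computations rest on the next lemma. Its proof is the usual one for functions that are additive on a large subset of a group.

\begin{lemma}\label{lem_add}
Every $H_{j,\lambda}$ meets $Z$. Let $t_0,\dots,t_n$ be maps from $\Lambda$ to an abelian group, with $\sum t_j(\lambda_j)=0$ for all $(\lambda_j)\in Z$. Then
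$$
t_j(\lambda)=\beta_j+\eta(\lambda),\qquad\sum\beta_j=0,
$$
for some constants $\beta_j$ and a homomorphism $\eta$ defined on $I$.
\end{lemma}
\pf Let $\Lambda^*$ be the set of sums of $n-1$ elements of $\Lambda$. It contains a translate of $\Lambda$, so it omits at most $|R|$ elements of $I$. By (D1), any four conditions of the form $\pm y+\text{const}\in\Lambda$ or $\pm y+\text{const}\in\Lambda^*$ have a common solution $y\in I$. Choosing $y\in\Lambda$ with $-\lambda-y\in\Lambda^*$ proves the first claim.

Fix $u\in I$ and $j\neq k$. If $x,x+u,y,y+u\in\Lambda$ and $-x-y-u\in\Lambda^*$, then comparing two points of $Z$ gives
$$
t_j(x+u)-t_j(x)=t_k(y+u)-t_k(y).
$$
For any two admissible values of $x$ there is a $y$ that serves both. So this difference is an element $\eta(u)$ independent of $x$ and $j$. Choosing $x$ with $x,\ x+u,\ x+u+u'\in\Lambda$ shows that $\eta$ is additive. Then $t_j-\eta$ is a constant $\beta_j$. Evaluating at a point of $Z$ gives $\sum\beta_j=0$.\done

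\subsection{The fundamental group}
We use Armstrong's theorem \cite{Ar}. If a group acts properly discontinuously on a simply connected, locally compact metric space, then the fundamental group of the quotient is the group modulo the subgroup generated by the elements with fixed points.

\begin{prop}\label{prop_pi}
$V$ is simply connected.
\end{prop}
\pf Since $\Phi$ is simply connected, van Kampen's theorem gives $\pi_1(V)=\pi_1(X/P)$.

The group $Q_0^{n+1}+P$ acts on $X$. Let $\Gamma\subset\Pi^{n+1}$ be the group of all lifts of its elements to $\hat X_0$, and let $\Gamma_P\subset\Gamma$ be the preimage of $P$. Then
$$
\Gamma/\Gamma_P=G,\qquad \hat X_0/\Gamma_P=X/P .
$$
Let $\Gamma_f$ be generated by the elements of $\Gamma_P$ that have fixed points. It is normal in $\Gamma$. By Lemma \ref{lem_univ} and Armstrong's theorem, it suffices to show that $|\Gamma/\Gamma_f|\leq2e^n$.

\smallskip\noindent{\em Step 1: $\Pi_1^{n+1}$ maps onto $\Gamma/\Gamma_f$.}
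For the toric data $\Gamma=\Pi_1^3$. For the elliptic data, $\Gamma/\Pi_1^{n+1}=\pi_1(A)\rtimes\mu_4$ is generated by its elements with linear part $i$. Such an element fixes a point of $\hat A_0$, whose coordinates lie over $\mu_4$-fixed points of $B$. Choose $(w_j)\in\hat X_0$ over this point. The rotation of $\DD$ by $2\pi/4e$ about $w_j$ lies in $\Pi$ and maps to $(1,0)\in Q$. The tuple of these rotations lies in $\Gamma_f$ and lifts the given element.

\smallskip\noindent{\em Step 2: $\Gamma/\Gamma_f$ is abelian.}
For $w\in\DD$ over a point of $\Lambda$, let $\rot(w)$ be the rotation by $2\pi/e$ about $w$. These rotations generate $\Pi_1$. If $(w_j)\in\hat X_0$ lies over $(\lambda_j)\in Z$, then
\begin{equation}\label{eq_rel}
(\rot(w_0),\dots,\rot(w_n))\in\Gamma_f,
\end{equation}
because this tuple maps to $(\iota_{\lambda_j})_j\in P_0$. We may replace a single $w_j$ by $\gamma w_j$, for any $\gamma\in\Pi_1$. So in the $j$-th factor, $\rot(w_j)$ commutes with $\Pi_1$ modulo $\Gamma_f$. By the first claim of Lemma \ref{lem_add}, every $w$ over $\Lambda$ occurs as such a $w_j$. With Step 1, this proves the assertion.

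\smallskip\noindent{\em Step 3: the order.}
Each projection $\Gamma\to\Pi$ is onto. So the class in $\Gamma/\Gamma_f$ of $\rot(w)$, placed in the $j$-th factor, depends only on the $\mu_r$-orbit of the point $\lambda\in\Lambda$ under $w$. Call it $t_j(\lambda)$. These classes generate $\Gamma/\Gamma_f$ and are killed by $e$. By \eqref{eq_rel} and Lemma \ref{lem_add}, $t_j=\beta_j+\eta$ with $\sum\beta_j=0$.

For the toric data, $I$ is cyclic and $e=2$, so $|\eta(I)|\leq2$. For the elliptic data, $\eta(i\lambda)=\eta(\lambda)$ holds on $\Lambda$, hence on $I$. Then $\eta(1)=\eta(i)=\eta(-1)$, and again $|\eta(I)|\leq2$. The $\beta_j$ generate a group of order at most $e^n$. Hence $|\Gamma/\Gamma_f|\leq2e^n$.\done

\subsection{The cohomology of the tangent sheaf}
Let $\chi$ be a character of $G$. For $H=H_{j,\lambda}$ define $m_H\in\{0,\dots,e-1\}$ by $\chi(\gamma_j+h(\lambda)\delta)=\zeta^{m_H}$. The $\chi$-part of $\pi_*\mc O_{V'}$ is a line bundle $\mc L_\chi^{-1}$, and
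\begin{equation}\label{eq_L}
e\mc L_\chi\sim\sum m_H\tilde H .
\end{equation}
The $\chi$-part of $\pi_*T_{V'}$ is
\begin{equation}\label{eq_T}
T_Y(-\log D_\chi)\otimes\mc L_\chi^{-1},\qquad D_\chi=\sum_{m_H\neq e-1}\tilde H .
\end{equation}
See \cite{Pa}. Both formulas can be read off from the local equation $z=y^e$, which gives $\partial_y=ey^{e-1}\partial_z$ and $y^{m+1}\partial_y=ey^mz\partial_z$.

Let $b:Y\to A'$ be any presentation of $Y$ as the blow-up of a manifold at a finite set of points, again with exceptional divisors $E_p$. For a smooth hypersurface $H\subset A'$ with normal bundle $\mc N_H$, there is a commutative diagram with exact rows
\begin{equation}\label{eq_diag}
\begin{array}{ccccccccc}
0&\to&T_Y&\to&b^*T_{A'}&\to&\bigoplus_pT_{E_p}(-1)&\to&0\\
&&\downarrow&&\downarrow&&\downarrow\\
0&\to&\mc N_{\tilde H}&\to&b^*\mc N_H&\to&\bigoplus_{p\in H}\mc N_{H,p}\otimes\mc O_{E_p\cap\tilde H}&\to&0 .
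\end{array}
\end{equation}
The lower row consists of sheaves on $\tilde H$. On global sections, the right arrow is the projection $T_pA'\to\mc N_{H,p}$.

\begin{lemma}\label{lem_van}
Let $\mc H$ be a finite set of smooth hypersurfaces of $A'$ whose strict transforms form a normal crossing divisor $D'$. Let $\mc L$ be a line bundle on $Y$ with $\mc L|_{E_p}=\mc O(k_p)$, $k_p\geq0$. Assume that
\begin{itemize}
\item[(a)] $H^1(Y,b^*T_{A'}\otimes\mc L^{-1})=0$;
\item[(b)] $H^0(\tilde H,b^*\mc N_H\otimes\mc L^{-1})=0$ for all $H\in\mc H$;
\item[(c)] if $k_p=0$, the spaces $T_pH$ with $p\in H\in\mc H$ have zero intersection; if $n=2$ and $k_p=1$, some $H\in\mc H$ contains $p$.
\end{itemize}
Then $H^1(Y,T_Y(-\log D')\otimes\mc L^{-1})=0$.
\end{lemma}
\pf By (b), $\mc N_{\tilde H}\otimes\mc L^{-1}$ has no sections. So the group in question is the kernel of
$$
H^1(T_Y\otimes\mc L^{-1})\to\bigoplus_{H\in\mc H}H^1(\mc N_{\tilde H}\otimes\mc L^{-1}).
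$$
Tensor \eqref{eq_diag} with $\mc L^{-1}$. By (a), an element of the kernel is the coboundary of sections $v_p$ of $T_{E_p}(-1-k_p)$. By (b), the coboundary map of the lower row is injective. So $v_p$ is killed by the right arrow for every $H\in\mc H$ through $p$.

If $k_p=0$, then $v_p\in T_pA'$ vanishes by (c). If $n=2$ and $k_p=1$, then $T_{E_p}(-2)$ is trivial, and $v_p$ vanishes at $E_p\cap\tilde H$ for some $H$. So $v_p=0$. In all other cases $T_{E_p}(-1-k_p)$ has no sections.\done

\begin{lemma}\label{lem_nontriv}
For $\chi\neq1$, the sheaf \eqref{eq_T} has $H^1=0$.
\end{lemma}
\pf We apply Lemma \ref{lem_van} with $\mc L=\mc L_\chi$ and $D'=D_\chi$. We take $A'=A$, except in Case 3. By \eqref{eq_L},
$$
k_p=\frac1e\sum_{H\ni p}m_H,\qquad\mc L=b^*\mc L_0\Big(-\sum k_pE_p\Big),\qquad \mc L_0\equiv\sum d_jf_j,
$$
where $d_j=\frac1e\sum_\lambda m_{H_{j,\lambda}}$. If $k_p=0$, all $n+1$ hypersurfaces through $p$ lie in $\mc H$. If $n=e=2$ and $k_p\neq0$, then $k_p=1$ and exactly one of them does. So (c) holds.

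\smallskip\noindent{\em Case 1: $n\geq3$.}
Some $m_H$ is nonzero, and this $H$ contains a point $p\in Z$. Since $k_p$ is an integer, $m_{H'}\neq0$ for a second hypersurface $H'$ through $p$. So at least two of the $d_j$ are positive. Thus $\mc L_0$ is nef of numerical dimension at least $2$, and $H^1(A,\mc L_0^{-1})=0$ by Kawamata--Viehweg vanishing. As $n\geq3$, we have $b_*\mc L^{-1}=\mc L_0^{-1}$ and $R^1b_*\mc L^{-1}=0$. Since $T_A$ is trivial, (a) follows.

Each $\mc N_H$ is trivial and $\dim H\geq2$. By Hartogs' theorem, the group in (b) is $H^0(H,\mc L_0^{-1})$. It vanishes because $\mc L_0|_H$ is nef and not numerically trivial.

\smallskip
In the remaining cases we have the toric data. The sums of two elements of $R$ that lie in $\Lambda$ are
$$
\pm1,\ \pm4,\ \pm5,\ \pm6,\ q/2\pm2,\ q/2\pm3 .
$$
Each comes from only one unordered pair, and that pair is not $\{3,-3\}$. Hence for $\lambda\in\Lambda$ the set
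$$
R_\lambda=\{\rho\in R\mid-\lambda-\rho\in\Lambda\}
$$
has at least four elements and contains both parities. For $k\neq j$ and $\rho\in R_\lambda$, the curves $H_{j,\lambda}$ and $H_{k,-\lambda-\rho}$ meet outside $Z$. So their strict transforms meet. Also $k_p\leq1$, so $Rb_*\mc L^{-1}=\mc L_0^{-1}$.

\smallskip\noindent{\em Case 2: $n=2$ and $\chi(\delta)=-1$.}
For each $j$, we have $m_{H_{j,\lambda}}=1$ for exactly one parity of $\lambda$. So $d_j\geq5$. Consider the normal sequence of $A\subset(\PP^1)^3$,
$$
0\to T_A\to\bigoplus_j\mc O_A(2f_j)\to\mc O_A(F)\to0 .
$$
The classes $\mc L_0-F$ and $\mc L_0-2f_j$ are ample, so Kodaira vanishing gives (a). Let $H=H_{j,\lambda}\in\mc H$. Since $R_\lambda$ contains both parities, $\tilde H$ meets some $\tilde H'$ with $m_{H'}=1$. Thus $\mc L\cdot\tilde H>0$ by \eqref{eq_L}. As $\mc N_H$ is trivial, (b) holds.

\smallskip\noindent{\em Case 3: $n=2$ and $\chi(\delta)=1$.}
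By symmetry assume $\chi(\gamma_0)=\chi(\gamma_1)=-1$ and $\chi(\gamma_2)=1$. Then $\mc L_0=d(f_0+f_1)$ with $d=N/2$, and $D_\chi=\sum_\lambda\tilde H_{2,\lambda}$.

Take $A'=\PP^1\times\PP^1$, with coordinates $x_0,x_1$. The surface $Y$ is its blow-up at $Z$, $(0,\infty)$ and $(\infty,0)$. The set $\mc H$ consists of $N$ curves $x_0x_1=\text{const}$. They pass through the two extra points with distinct tangents, and $k_p=0$ there. So (c) still holds. The group in (a) is $H^1(A',T_{A'}(-d,-d))$, which is zero by the K\"unneth formula. Finally $\deg\mc N_H=2$, while $\mc L\cdot\tilde H_{2,\lambda}=|R_\lambda|\geq4$. This gives (b).\done

\begin{lemma}\label{lem_triv}
The $\mu_r$-invariant part of $H^1(Y,T_Y(-\log D))$ is zero.
\end{lemma}
\pf Use \eqref{eq_diag} with $A'=A$. For $H=H_{j,\lambda}$, the form $dz_j$ trivializes $\mc N_H$. As $H$ meets $Z$, the bundle $\mc N_{\tilde H}$ has no sections. So we must show that an invariant class $\xi\in H^1(T_Y)$ is zero if its images in all the $H^1(\mc N_{\tilde H})$ are zero.

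For the toric data $H^1(T_A)=0$. For the elliptic data, multiplication by $i$ acts on $H^1(T_A)$ by $-1$, since this space is spanned by the classes $d\bar z_j\otimes v$ with $v$ a constant vector field. In both cases $\xi$ maps to zero in $H^1(b^*T_A)=H^1(T_A)$. So $\xi$ is the coboundary of vectors $v_p\in T_pA$, $p\in Z$.

By the lower row of \eqref{eq_diag}, there are numbers $t_j(\lambda)\in\C=H^0(\mc N_{H_{j,\lambda}})$ such that
$$
dz_j(v_p)=t_j(\lambda_j)\qquad\text{for all }p=(\lambda_0,\dots,\lambda_n)\in Z .
$$
Since $\sum dz_j=0$ on $A$, Lemma \ref{lem_add} applies. There is no nonzero homomorphism $I\to\C$, so each $t_j$ is a constant $\beta_j$. Thus the $v_p$ are the values of the translation invariant vector field $\sum\beta_j\partial_{z_j}$. This field is holomorphic on $A$, so $\xi=0$.\done

\begin{prop}\label{prop_rigid}
$H^1(V,T_V)=0$.
\end{prop}
\pf The action of $\mu_r=P/P_0$ on $V'$ commutes with $G$. By Lemmas \ref{lem_nontriv} and \ref{lem_triv}, $H^1(V',T_{V'})^{\mu_r}=0$. For $n=2$ this is the claim.

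For $n\geq3$, it says that $H^1(V,T_V(-\log\mc B))=0$, where $\mc B$ is the branch divisor of $V'\to V$. This divisor is a disjoint union of copies of $\Phi$, with normal bundles of the form $\mc O(-k)$. So $H^1(\mc N_{\mc B})=0$ by \S\ref{sec_res}. The claim follows from the exact sequence $0\to T_V(-\log\mc B)\to T_V\to\mc N_{\mc B}\to0$.\done

\section{Proof of Theorem \ref{thm2}}

A rigid manifold can have nodal degenerations, as the quadric shows. The next proposition excludes this when the canonical bundle is ample.

\begin{prop}\label{prop_fam}
Let $f:\mc X\to\Delta$ be a flat proper holomorphic map whose fibres $\mc X_t$ are connected and have at most nodes. If one fibre is isomorphic to $V$, then all fibres are.
\end{prop}
\pf By Proposition \ref{prop_rigid} and the Fr\"olicher--Nijenhuis rigidity theorem, $f$ is a product over some nonempty open set. The relative dualizing sheaf is a line bundle. By Grauert's semicontinuity theorem, the set
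$$
\{t\in\Delta\mid h^0(\mc X_t,mK)\geq h^0(V,mK)\}
$$
is closed and analytic, so it is $\Delta$ for every $m$. Nodes are canonical singularities. Hence the blow-up of the nodes of any fibre is of general type, and it has a finite automorphism group \cite[\S14]{Ue}. So no fibre has a nonzero holomorphic vector field.

Let $\mc T$ be the sheaf of derivations of $\mc O_{\mc X}$. Consider the map of coherent sheaves
$$
f_*\mc T\to f_*\mc O_{\mc X}=\mc O_\Delta,\qquad\theta\mapsto\theta(t).
$$
Its image is a coherent ideal. It is nonzero where $f$ is a product, hence nonzero at every point $t_0$. Let $\theta(t)=(t-t_0)^k$ generate it at $t_0$.

Suppose $k>0$. Then $\theta$ induces a vector field on $\mc X_{t_0}$, which must be zero. By flatness $\theta/(t-t_0)$ is again a derivation, contrary to the choice of $k$. So $\theta(t)=1$, and the flow of $\theta$ trivializes $f$ near $t_0$.\done

By Proposition \ref{prop_fam}, every manifold deformation equivalent to $V$ is isomorphic to $V$, and $V$ is not a fibre of a nodal degeneration. This is part (2) of Theorem \ref{thm2}. The other claims are Propositions \ref{prop_ample}, \ref{prop_inf} and \ref{prop_pi}.\done

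\end{document}
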